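\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fp}{\F_p}
\newcommand{\fpb}{\overline\F_p}
\newcommand{\qpb}{\overline\Q_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dom}{\mathrm{dom}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\JH}{JH}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
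\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Herzig's conjecture fails for $n\ge 4$]{Herzig's weight conjecture for tame Galois representations fails in every dimension $n\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Herzig's Serre-type conjecture for $\GL_n$ over $\Q$, for every $n\ge4$ and every prime $p>2n$. We give explicit tame inertial representations $\tau$ such that no Galois representation restricting to $\tau$ has the predicted set of regular Serre weights. For even $n$ the counterexamples can be taken to be automorphic. The proof combines a cancellation in the reduction of a cuspidal representation of $\GL_n(\fp)$, weight cycling, and a case of local--global compatibility at $p$ for torsion classes over $\Q$, which we establish.
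\end{abstract}

\maketitle

\section{Introduction}

Serre's conjecture, now a theorem of Khare and Wintenberger \cite{KW}, reads off the weight of a two-dimensional modular mod~$p$ Galois representation from its restriction to an inertia group $I_p$. Ash, Doud, Pollack and Sinnott \cite{AS}, \cite{ADP} began the study of the same question for
\[
\rho:G_\Q=\Gal(\overline\Q/\Q)\to\GL_n(\fpb).
\]
Here a weight is an irreducible representation $F$ of $\GL_n(\fp)$ over $\fpb$. Let $W(\rho)$ be the set of regular weights $F$ such that $\rho$ is attached to a Hecke eigenclass in $H^e(\Gamma_1(N),F)$ for some $e\ge 0$ and some $N$ prime to $p$. For tame $\tau=\rho|_{I_p}$, Herzig defined a Deligne--Lusztig representation $V(\tau)$ and an operator $\cR$ on weights, and set $W^?(\tau)=\cR(\JH(\overline{V(\tau)}))$. The definitions are recalled in \S\ref{sec:notation}.

\begin{conj}[{\cite[conj.~1.1]{Her}}]\label{conj}
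If $\rho$ is irreducible, odd and tame at $p$, then $W(\rho)=W^?(\rho|_{I_p})$.
\end{conj}

Herzig supported this with computations for $n=3$ and with automorphic inductions for $n=4$. For sufficiently generic $\tau$ much more is now known. Le, Le Hung, Levin and Morra proved the analogue for definite unitary groups \cite{LLL}, \cite{LLLM}, and Le and Le Hung treated $\GL_n$ over CM fields \cite{LL}, in both cases under further global hypotheses. Without genericity, Bartlett, Le Hung and Levin \cite{BLL} proved a Breuil--M\'ezard form of the weight conjecture for unitary groups of rank three. Bhatt, Gee and Kisin \cite{BGK} proposed another explicit set of weights for all $\tau$, showed that it bounds the weights of crystalline lifts, and showed that it agrees with $W^?(\tau)$ for generic $\tau$. See also \cite{GHS}.

Conjecture~\ref{conj} has no genericity hypothesis. We show that it is false.

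\begin{thm}\label{thm:main}
Conjecture~\ref{conj} fails for every $n\ge4$ and every prime $p>2n$. If $n$ is even, it fails for some $\rho$ that is attached to a Hecke eigenclass in some Serre weight.
\end{thm}

The failure depends only on $\rho|_{I_p}$. Choose integers $a,b$ and $c=(c_1,\dots,c_{n-3})$ with
\begin{equation}\label{eq:abc}
p-3\ge a\ge b+2,\qquad b\ge c_1+3,\qquad c_1>\dots>c_{n-3}\ge0 .
\end{equation}
This is possible when $p\ge n+4$. Let $\omega_n$ be the fundamental character of niveau $n$, and put
\begin{equation}\label{eq:tau}
\delta=(a,b,b,c_1+1,c_2,\dots,c_{n-3}),\quad m=\sum_{i=1}^n\delta_ip^{i-1},\quad \tau=\bigoplus_{i=0}^{n-1}\omega_n^{mp^i}.
\end{equation}
With $\eta=(n-1,\dots,1,0)$, define two regular weights
\[
F_1=F\big((b+p,a,b,c)-\eta\big),\qquad F_2=F\big((a+p,b-1+p,b,c)-\eta\big).
\]

\begin{thm}\label{thm:precise}
Let $n\ge4$ and $p>2n$, and let $\tau$ be as in \eqref{eq:tau}. Then $F_1\in W^?(\tau)$. If $\rho|_{I_p}\cong\tau$ and $F_1\in W(\rho)$, then $W(\rho)$ contains a weight outside $W^?(\tau)$. In particular $W(\rho)\ne W^?(\tau)$ for every $\rho$ with $\rho|_{I_p}\cong\tau$.
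\end{thm}

For example, if $n=4$ and $p\ge11$ one can take $m=5+3p+3p^2+p^3$. Then $F_1=F(p,3,2,0)$ and $F_2=F(p+2,p,2,0)$.

The extra weight in the theorem is a constituent of an explicit parabolic induction. We expect it to be $F_2$, the only such constituent besides $F_1$ that is allowed by \cite{BGK}. We do not prove this, and we do not prove that $F_1\in W(\rho)$. Our examples are consistent with the conjecture of \cite{BGK} and with the theorems for generic $\tau$. The case $n=3$ of conjecture~\ref{conj} remains open, and we say nothing about primes $p\le 2n$.

The proof has three parts. First we show that $F_2\notin W^?(\tau)$. A count with projective modules for the Frobenius kernel suggests that $\overline{V(\tau)}$ has exactly one constituent giving rise to $F_2$. However, the relevant projective module decomposes over $\GL_n(\fp)$, and the constituent in question belongs to another summand. The tool here is the formula of Chastkofsky and Jantzen \cite{Cha}, \cite{Jan81}.

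Second, we apply weight cycling to $F_1$. This technique is due to Buzzard for $\GL_2$ and to Emerton, Gee and Herzig \cite{EGH} in higher rank. It shows that if $F_1\in W(\rho)\subseteq W^?(\tau)$, then a certain Hecke operator $U$ at $p$ has a non-zero eigenvalue on the $\rho$-part of cohomology.

Third, we show that such an eigenvalue forces $\rho|_{G_p}$ to have a one-dimensional constituent (thm.~\ref{thm:ord}), which is impossible for our $\tau$. The classes involved need not lift to characteristic zero. We adapt to $\Sp_{2n}/\Q$ the degree-shifting method developed over CM fields in \cite{ACC}, \cite{CN}, \cite{Hev}. Only the place $p$ is available, and the shift is obtained by cup products at that place.

The third part uses the vanishing theorem of Yang and Zhu \cite{YZ}, which is the source of the bound $p>2n$. Like Scholze's construction of Galois representations over $\Q$ \cite{Sch}, it also uses Arthur's classification for $\Sp_{2n}$ \cite{Art}. The inputs to that classification which had been outstanding are supplied by \cite{AGIKMS} and \cite{HD}. These two papers and \cite{YZ} are cited as preprints.

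Section~\ref{sec:modp} collects the modular representation theory that we need, and section~\ref{sec:pred} applies it to $\tau$. Section~\ref{sec:cycling} treats weight cycling and section~\ref{sec:ord} local--global compatibility. The two theorems above are proved in section~\ref{sec:proof}.

\section{Notation}\label{sec:notation}

Throughout, $n\ge3$ and $p$ is odd. We write $G_p\supset I_p$ for decomposition and inertia groups at $p$, and $\omega$ for the mod~$p$ cyclotomic character. Let $G=\GL_n$, with diagonal torus $T$, character group $X(T)=\Z^n$, dominance order $\le$ and longest Weyl element $w_0$. For $A\subseteq\{1,\dots,n\}$ put $\epsilon_A=\sum_{i\in A}\epsilon_i$, and let $\mathbf 1_j=\epsilon_1+\dots+\epsilon_j$.

Let $L(\lambda)$ be the simple $G$-module over $\fpb$ of highest weight $\lambda$. Let $W(\lambda)$ be the dual Weyl module, defined for all $\lambda$ as an Euler characteristic. The set $X_1(T)$ consists of the $\lambda$ with $0\le\lambda_i-\lambda_{i+1}\le p-1$. The Serre weights are the $F(\lambda)=L(\lambda)|_{G(\fp)}$ with $\lambda\in X_1(T)$, and $F(\lambda)$ determines $\lambda$ modulo $(p-1)\Z\mathbf 1_n$. The weight $F(\lambda)$ is \emph{regular} if $\lambda_i-\lambda_{i+1}<p-1$ for all $i$. The operator $\cR$ sends $F(\lambda)$ to the regular weight whose highest weight is congruent to $w_0\lambda-\eta$ modulo $(p-1)X(T)$.

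Suppose $\tau=\bigoplus_i\omega_n^{mp^i}$ has $n$ distinct summands. Then $V(\tau)$ is the cuspidal representation of $G(\fp)$ attached to the Teichm\"uller lift $\theta$ of the character $x\mapsto x^m$ of $\F_{p^n}^\times\subset G(\fp)$ \cite[\S6.4]{Her}.

Let $P\subset G$ be the stabiliser of the hyperplane $\langle e_2,\dots,e_n\rangle$, with unipotent radical $U_P$. Let $P'$ be the stabiliser of the line $\langle e_1\rangle$, and $M=P\cap P'=\GL_1\times\GL_{n-1}$. Let $\cP,\cP'\subset G(\Z_p)$ be the preimages of $P(\fp)$, $P'(\fp)$. Put $t=\diag(p^{-1},1,\dots,1)$. Then $t\cP t^{-1}=\cP'$ and $tU_P(\Z_p)t^{-1}=U_P(p\Z_p)$.

\subsection{Cohomology and Hecke operators}\label{sub:coh}

Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $\F$. Let $H$ be a linear algebraic group over $\Q$ and $K=K^pK_p\subset H(\A^\infty)$ a compact open subgroup. For a finitely generated $\cO$-module $D$ with continuous $K_p$-action, put
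\[
\cA_H(K,D)=\{f:H(\A^\infty)\to D\ :\ f(gk)=k_p^{-1}f(g)\text{ for all }k\in K\}
\]
and $H^i_H(K,D)=H^i(H(\Q),\cA_H(K,D))$. For neat $K$ this is the cohomology of the locally symmetric space of $H$.

For $H=G$ we also use $H^i_+(K,D)$, defined with the subgroup $G(\Q)^+$ of positive determinant. Thus $H^i_G$ is the part of $H^i_+$ fixed by $G(\Q)/G(\Q)^+$. With $U_1(N)$ as in \cite[\S10]{Her}, Shapiro's lemma gives a Hecke-equivariant isomorphism $H^i_+(U_1(N),F)\cong H^i(\Gamma_1(N),F)$.

Let $\T$ be the spherical Hecke algebra of $G$ over $\cO$ outside a finite set of primes $\Sigma\ni p$. If $\Sigma$ is the set of primes dividing $Np$ and $\mm\subset\T$ is the maximal ideal attached to $\rho$, then $\rho$ occurs in level $N$ and weight $F$ exactly when $H^*_+(U_1(N),F)_\mm\ne0$.

Suppose $t\in H(\Q_p)$. A \emph{$t$-module} is a module $D$ as above with an endomorphism $h$ such that $hk=(tkt^{-1})h$ for $k\in K_p\cap t^{-1}K_pt$. Writing $K_ptK_p=\coprod_u utK_p$ with $u\in K_p$, we define
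\[
(Uf)(g)=\sum_u u\,h\,f(gut).
\]
This operator commutes with $H(\Q)$ and with Hecke operators away from $p$. A superscript $\ord$ denotes the largest direct summand of a cohomology group on which $U$ is invertible. A representation $\sigma$ of $M(\fp)$ is a $t$-module for $\cP$ with $h=1$. In that case $u$ runs over $U_P(\Z_p)/U_P(p\Z_p)$.

\section{Representations of $\GL_n(\fp)$ in characteristic $p$}\label{sec:modp}

\subsection{Generalities}

We use square brackets for the shift by $\eta$:
\[
W[\mu]=W(\mu-\eta),\qquad L[\mu]=L(\mu-\eta),\qquad F[\mu]=F(\mu-\eta).
\]
So $W[w\mu]=\sgn(w)W[\mu]$. The module $L[\mu]$ is defined for strictly decreasing $\mu$. The weight $F[\mu]$ is defined if moreover all $\mu_i-\mu_{i+1}\le p$, and it is regular if all $\mu_i-\mu_{i+1}\le p-1$.

Let $\mu_\dom$ be the dominant permutation of $\mu$. Write $\xi\preceq\mu$ if $\xi_\dom\le\mu_\dom$ and the entries of $\xi$ and $\mu$ agree modulo $p$ up to order. By the linkage principle \cite[II.6.13]{Jan}, if $L[\xi]$ occurs in $W[\mu]$ then $\xi\preceq\mu$.

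\begin{df}
We say that $\mu$ has \emph{height} $j$ if $\mu=r+p\epsilon_A$ with $\#A=j$ and $0\le r_i\le p-2$ for all $i$. The multiset of the $r_i$ is the multiset of \emph{residues} of $\mu$.
\end{df}

If $\mu$ has height $j$ and $\xi\preceq\mu$, then $\xi$ has height $j$ and the same residues. Indeed, the entries of $\xi$ lie between the extreme entries of $\mu$ and have the same sum. In particular, if $\mu$ has height $0$ then $W[\mu]$ is either zero or $\pm L[\mu_\dom]$.

\subsection{Projective modules}

For $\mu\in X_1(T)$ put
\[
\mu^*=(p-1)\eta+w_0\mu\in X_1(T),\qquad E(\mu)=F(\mu^*).
\]
Every Serre weight has this form, and $\cR(E(\mu))$ is the regular weight with highest weight congruent to $\mu-\eta$ modulo $p-1$.

Let $\widehat L$, $\widehat Z$, $\widehat Q$ denote the simple, baby Verma and indecomposable projective $G_1T$-modules, and let $\St=\ch L((p-1)\eta)$. We recall from \cite[II.9, II.11]{Jan} that
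\[
\ch\widehat Q(\mu^*)=\St\cdot q_\mu,\qquad q_\mu=\sum_\xi q_\mu(\xi)e(\xi),
\]
where $q_\mu(\xi)=[\widehat Z((p-1)\eta+\xi):\widehat L(\mu^*)]$. The element $q_\mu$ is $S_n$-invariant, $q_\mu(\mu)=1$, and $q_\mu(\xi)\neq0$ implies $\xi\preceq\mu$.

The theorem of Chastkofsky and Jantzen states that $\St\cdot q_\mu$ is the Brauer character of a projective $G(\fp)$-module, in which the projective cover of $E(\mu')$ has multiplicity
\begin{equation}\label{eq:CJ}
m(\mu,\mu')=\sum_{\nu\text{ dominant}}[L(\mu'^*)\otimes L(\nu):L(\mu^*+p\nu)]_G .
\end{equation}
See \cite{Cha} and \cite[2.7--2.10]{Jan81}, and the appendix of \cite{Her} for the extension to $\GL_n$. Note that $m(\mu,\mu)\ge1$.

\begin{lm}\label{lm:extra}
Suppose $m(\mu,\mu')\ne0$ and $E(\mu')\not\cong E(\mu)$. Then there is a dominant $\nu\notin\Z\mathbf 1_n$ such that $\mu'+p\nu=\xi+\zeta$, where $\xi\preceq\mu$ and $\zeta$ is a weight of $L(\nu)$.
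\end{lm}

\begin{proof}
Choose a dominant $\nu$ such that the term of $-w_0\nu$ in \eqref{eq:CJ} is non-zero. It is not in $\Z\mathbf 1_n$, as $E(\mu')\not\cong E(\mu)$. The $G_1T$-module $L(\mu'^*)\otimes L(\nu)^\vee$ has the constituent $\widehat L(\mu^*-pw_0\nu)$. Hence the projective module $\widehat Q(\mu^*-pw_0\nu)\otimes L(\nu)$ surjects onto $\widehat L(\mu'^*)$, and so has $\widehat Q(\mu'^*)$ as a summand. Dividing characters by $\St$, we see that $e(w_0\mu')$ occurs in $e(-pw_0\nu)\,q_\mu\ch L(\nu)$. Now apply $w_0$.
\end{proof}

\subsection{A parabolic induction}

\begin{lm}\label{lm:ind}
Let $\lambda\in X(T)$ with $\lambda_2\ge\dots\ge\lambda_n$, and let $\sigma$ be the dual Weyl module of $M$ of highest weight $\lambda$. In the Grothendieck group of $G(\fp)$-modules,
\[
\Ind_{P(\fp)}^{G(\fp)}\sigma=\Ind_{P'(\fp)}^{G(\fp)}\sigma=\sum_{A\subseteq\{2,\dots,n\}}(-1)^{\#A}\,W(\lambda+p\epsilon_A-\#A\cdot\epsilon_1).
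\]
\end{lm}

\begin{proof}
For each eigenvalue in $\fp$, a semisimple element of $G(\fp)$ has as many stable lines as stable hyperplanes. So the two inductions have the same Brauer character.

On the projective space $G/P$, let $\mathcal H\subset\cO_{G/P}^n$ be the tautological hyperplane and $\mathcal L$ the quotient line bundle. The map $\mathrm{Fr}^*\mathcal H\to\cO_{G/P}^n\to\mathcal L$ is $G(\fp)$-equivariant. Its zero scheme is given in affine coordinates by $y_i^p=y_i$, so it is the reduced set of $\fp$-points. The structure sheaf of this set is therefore resolved by the Koszul complex with terms $\bigwedge^j(\mathrm{Fr}^*\mathcal H\otimes\mathcal L^{-1})$. The $j$-th term is a homogeneous bundle with weights $p\epsilon_A-j\epsilon_1$, where $A\subseteq\{2,\dots,n\}$ and $\#A=j$. Tensor with the bundle attached to $\sigma$ and take Euler characteristics, using Brauer's formula \cite[II.5.8]{Jan}.
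\end{proof}

\section{The predicted weights}\label{sec:pred}

In this section $n\ge4$, and $\delta$, $m$, $\tau$ are as in \eqref{eq:abc} and \eqref{eq:tau}. The digit $a$ occurs only once in $\delta$, so the $n$ summands of $\tau$ are distinct. Write $\overline V=\overline{V(\tau)}$ and
\begin{align*}
\alpha&=(b+p,a,b,c), &\beta&=(a+p,b-1+p,b,c),\\
\beta^-&=(b+p,b-1+p,a,c), &\beta^+&=(a+p,b+p,b-1,c).
\end{align*}
Thus $F_1=F[\alpha]$ and $F_2=F[\beta]$, and $\beta^-<\beta<\beta^+$.

\subsection{The reduction of $V(\tau)$}

Call $\xi\in X(T)$ a \emph{$\tau$-weight} if $\sum\xi_ip^{i-1}\equiv m\pmod{p^n-1}$. By \cite[7.3]{DL}, the tensor product of $V(\tau)$ with the Steinberg representation is $\Ind_{\F_{p^n}^\times}^{G(\fp)}\theta$. Computing the inner product of $\St\cdot q_\mu$ with $V(\tau)$ in two ways gives
\begin{equation}\label{eq:count}
\sum_{\xi\text{ a $\tau$-weight}}q_\mu(\xi)=\sum_{E(\mu')}m(\mu,\mu')\,[\overline V:E(\mu')].
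\end{equation}
By uniqueness of expansions in base $p$, a weight $r+p\epsilon_A$ with $0\le r_i\le p-2$ is a $\tau$-weight if and only if
\begin{equation}\label{eq:digits}
\delta=r+\epsilon_{A+1},
\end{equation}
where indices are taken modulo $n$.

\begin{lm}\label{lm:two}
The $\tau$-weights of height $2$ with residues $\{a,b,b-1,c_1,\dots,c_{n-3}\}$ are $(a+p,b-1,b+p,c)$ and $(a,b+p,b-1+p,c)$. They are permutations of $\beta^+$ and $\beta^-$ respectively.
\end{lm}

\begin{proof}
In \eqref{eq:digits} we have $r_i\in\{\delta_i,\delta_i-1\}$. This forces $r_1=a$, $\{r_2,r_3\}=\{b,b-1\}$ and $r_4=c_1$. So $A$ consists of $3$ and one of $1$, $2$.
\end{proof}

\begin{prop}\label{prop:JH}
The weights $E(\delta)$ and $E(\alpha)$ are constituents of $\overline V$. The weight $E(\beta)$ is not.
\end{prop}

\begin{proof}
Let $\mu$ be $\delta$ or $\alpha$. Both $\delta$ and the permutation $(a,b,b+p,c)$ of $\alpha$ are $\tau$-weights, so the left side of \eqref{eq:count} is positive. It suffices to show that only $E(\mu)$ can contribute to the right side.

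Suppose not, and take $\mu'+p\nu=\xi+\zeta$ as in lemma~\ref{lm:extra}. Let $s(\cdot)$ denote the largest entry minus the smallest. Then $s(\mu')+ps(\nu)\le s(\mu)+s(\nu)$, so
\[
p-1\le(p-1)s(\nu)\le s(\mu).
\]
This excludes $\mu=\delta$, since $s(\delta)\le a$. For $\mu=\alpha$ we have $s(\alpha)\le b+p<2p-2$, so $s(\nu)=1$. Two consecutive entries of $\mu'+p\nu$ differ by at least $p$, so two consecutive entries of $\xi_\dom$ differ by at least $p-1$. But $\xi\preceq\alpha$ has one entry in $[p,b+p]$, and its other entries lie in $[0,a]$ and include $a$. Its gaps are thus at most $\max(a,b+p-a)\le p-2$, a contradiction.

Now take $\mu=\beta$. By lemma~\ref{lm:two} and since $\beta^+\not\preceq\beta$, the left side of \eqref{eq:count} equals
\[
q_\beta(\beta^-)=[\widehat Z((\beta^-)^*):\widehat L(\beta^*)].
\]
The entries of $\beta$ are distinct modulo $p$, and only the residues $a$ and $b$ lie in $[b,a]$. So $\beta^*$ and $(\beta^-)^*$ are mirror images in adjacent alcoves, with $\beta^*$ the lower one. The weight $\lambda=(p-1)\eta+w_0(b+p,b-1+p,b,c)$ lies on the common wall and on no other wall. Translation to $\lambda$ is exact, and it sends $\widehat Z((\beta^-)^*)$ to $\widehat Z(\lambda)$ and $\widehat L(\beta^*)$ to $\widehat L(\lambda)$ \cite[II.9.22]{Jan}. Hence $q_\beta(\beta^-)\le1$.

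We claim that $m(\beta,\delta)\ge1$. Take $\nu=(0,\dots,0,-1,-1)$. Then
\begin{align*}
\delta^*+\eta&=p\eta+w_0(a,b,b,c_1+1,c_2,\dots),\\
\beta^*+p\nu+\eta&=p\eta+w_0(a,b-1,b,c_1,c_2,\dots).
\end{align*}
The weight $\delta^*$ lies on exactly one reflection hyperplane, namely $\langle x+\eta,\epsilon_{n-2}-\epsilon_{n-1}\rangle=p$. The weight $\beta^*+p\nu$ lies in the adjacent alcove above that hyperplane. Their difference is a permutation of $\nu$, so the translate of $L(\delta^*)$ from $\delta^*$ to $\beta^*+p\nu$ is a summand of $L(\delta^*)\otimes L(\nu)$. The translate of a simple module off a wall contains the simple module of the upper adjacent alcove \cite[II.7.19--7.20]{Jan}. So $L(\beta^*+p\nu)$ occurs in $L(\delta^*)\otimes L(\nu)$, and the claim follows from \eqref{eq:CJ}.

Since $E(\delta)\not\cong E(\beta)$, equation \eqref{eq:count} now gives
\[
1\ge[\overline V:E(\beta)]+[\overline V:E(\delta)].
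\]
The last term is positive, so $[\overline V:E(\beta)]=0$.
\end{proof}

\begin{lm}\label{lm:crit}
Let $F[\mu]\in W^?(\tau)$, where $\mu$ has height $j\le n-1$. If $j>0$, assume that its residues are at most $a$. Then one of the following holds.
\begin{enumerate}
\item $E(\mu)\in\JH(\overline V)$, and there is a $\tau$-weight $\xi\preceq\mu$.
\item $j>0$ and $\mu-(p-1)\mathbf 1_j=\delta$.
\end{enumerate}
In both cases the multiset of entries of $\delta$ arises from the residues of $\mu$ by adding $1$ to $j$ of them.
\end{lm}

\begin{proof}
The weight $F[\mu]$ is regular, and the only difference $\mu_i-\mu_{i+1}$ that can equal $p-1$ is the $j$-th. So $\cR^{-1}(F[\mu])$ consists of $E(\mu)$ and, if $j>0$ and $\mu_j-\mu_{j+1}=p-1$, of $E(\mu-(p-1)\mathbf 1_j)$. By \eqref{eq:count}, if $E(\mu')\in\JH(\overline V)$ then there is a $\tau$-weight $\xi\preceq\mu'$. The weight $\mu'=\mu-(p-1)\mathbf 1_j$ is dominant of height $0$, so for it \eqref{eq:digits} forces $\mu'=\delta$. The last assertion also follows from \eqref{eq:digits}.
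\end{proof}

\subsection{The constituents of a parabolic induction}

Let $\sigma$ be the simple $M$-module of highest weight $\alpha-\eta$, and put $I=\Ind_{P(\fp)}^{G(\fp)}\sigma$.

\begin{prop}\label{prop:local}
\begin{enumerate}
\item $F_1\in W^?(\tau)$, and $F_1$ occurs exactly once in $I$.
\item All other constituents of $I$ are regular, and none of them lies in $W^?(\tau)$. One of them is $F_2$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $F_1=\cR(E(\alpha))\in W^?(\tau)$ by prop.~\ref{prop:JH}. As $(a,b,c)$ has height $0$, the module $\sigma$ is a dual Weyl module for $M$. We may lower the first entry of its highest weight by $p-1$ without changing its restriction to $M(\fp)$. Lemma~\ref{lm:ind} then gives $I=\sum_{j=0}^{n-1}I_j$, where
\begin{equation}\label{eq:Ij}
I_j=(-1)^j\sum_{A\subseteq\{2,\dots,n\},\ \#A=j}W[(b+1-j,a,b,c)+p\epsilon_A].
\end{equation}
Note that $b\ge n-1$. Every $L[\mu]$ occurring in the virtual $G$-module $I_j$ has height $j$ and residues
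\[
R_j=\{b+1-j,\,a,\,b,\,c_1,\dots,c_{n-3}\}.
\]

If $\mu-\eta$ is not restricted, then $\mu=r+p\mathbf 1_j$ with $r$ strictly decreasing. By Steinberg's tensor product theorem and Brauer's formula, $L[\mu]$ restricts on $G(\fp)$ to $\sum_{\#A=j}W[r+\epsilon_A]$. All weights in this sum have height $0$, because $a+1\le p-2$.

So each constituent of $I$ is $F[\mu]$, where $\mu$ has height $0$, or has height $j\in[1,n-1]$ and residues $R_j$. In every case $\sum\mu_i=\sum\alpha_i+(j-1)(p-1)$, where $j$ is the height. Hence the isomorphism class of $F[\mu]$ determines $j$ and $\mu$. For $j\ge1$, the multiplicity of $F[\mu]$ in $I$ is therefore that of $L[\mu]$ in $I_j$. We consider each height in turn.

\emph{Height $0$.} The weight $F[\mu]$ is regular. The entries of $\mu$ are distinct and those of $\delta$ are not, so $F[\mu]\notin W^?(\tau)$ by lemma~\ref{lm:crit}.

\emph{Height $1$.} The residue $b$ occurs twice in $R_1$, so the only strictly decreasing weight of height $1$ with these residues is $\alpha$. The only non-zero term in \eqref{eq:Ij} has $A=\{3\}$. Thus $I_1=W[\alpha]=L[\alpha]$, which proves (1).

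\emph{Height $j\ge3$.} Only two elements of $R_j$ are at least $b-1$, while three entries of $\delta$ are at least $b$. So $F[\mu]\notin W^?(\tau)$ by lemma~\ref{lm:crit}. Suppose that $F[\mu]$ is not regular, that is, $\mu_j-\mu_{j+1}=p$. Then the residues of $\mu$ are in weakly decreasing order and the $j$-th equals the $(j+1)$-th. The repeated residue must be $b+1-j=c_i$ for some $i$, and it occupies positions $i+2$ and $i+3$. So $j=i+2$ and $c_i=b-1-i$. This contradicts $c_i\le c_1-(i-1)\le b-2-i$.

\emph{Height $2$.} The elements of $R_2$ are distinct, so $F[\mu]$ is regular. Suppose $F[\mu]\in W^?(\tau)$. Case (2) of lemma~\ref{lm:crit} is impossible, since $a$ would not be a residue of $\mu$. By lemma~\ref{lm:two} we get $\mu\ge\beta^-$. Comparing the sums of the first three entries shows that the first three residues of $\mu$ are $a$, $b$, $b-1$ in some order. So $\mu\in\{\beta^-,\beta,\beta^+\}$. The weight $\beta^+-\eta$ is not restricted, and $\beta$ is excluded by prop.~\ref{prop:JH}. It remains to show that $L[\beta^-]$ does not occur in $I_2$, and that $L[\beta]$ does.

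The term $A=\{2,3\}$ of $I_2$ is $W[\beta^+]$. In any other term the three largest entries have sum at most $a+b+c_1+2p<a+2b-1+2p$, so that term contains neither $L[\beta^-]$ nor $L[\beta]$. The weights $\beta^\pm$ and $\beta$ differ only in the first three entries. By \cite[II.5.21]{Jan} we may compute their multiplicities in $W[\beta^+]$ for $\GL_3$, omitting $c$. There, Steinberg's theorem and Brauer's formula give
\[
L[\beta^+]=W[a,b,b-1]\otimes\big({\textstyle\bigwedge^2}\fpb^3\big)^{(1)}=W[\beta^+]-W[\beta]+W[\beta^-].
\]
Moreover $W[\beta]-W[\beta^-]=L[\beta]$ by \cite[prop.~3.18]{Her}. So $W[\beta^+]=L[\beta^+]+L[\beta]$ for $\GL_3$, as required.
\end{proof}

\begin{rk}\label{rk:BGK}
In the present normalisation, the set proposed in \cite{BGK} consists of the $F[\mu]$ for which some $\tau$-weight $\xi$ satisfies $\xi_\dom\uparrow\mu$. Here $\uparrow$ is the linkage order for the unshifted action of the affine Weyl group. That set contains $F_1$, and it contains $F_2$ because $\beta^-\uparrow\beta$. The proof above shows that it contains no other constituent of $I$. In particular, the regular part of that set differs from $W^?(\tau)$ for all $n\ge4$ and $p\ge n+4$.
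\end{rk}

\section{Weight cycling}\label{sec:cycling}

The following is a form of the argument of \cite[\S2]{EGH} that allows cohomology in several degrees.

\begin{prop}\label{prop:cycling}
Let $F=F(\lambda)$ with $\lambda_1>\lambda_2$, and let $\sigma$ be the simple $M$-module of highest weight $\lambda$. Assume that $\sigma$ is a dual Weyl module and that $F$ occurs once in $\Ind_{P(\fp)}^{G(\fp)}\sigma$. Let $K=K^pG(\Z_p)$ and let $\mm\subset\T$ be a maximal ideal. Suppose that $H^*_+(K,F)_\mm\ne0$, and that $H^*_+(K,F')_\mm=0$ for every other constituent $F'$ of this induction. Then $H^*_+(K^p\cP,\sigma)^\ord_\mm\ne0$.
\end{prop}

\begin{proof}
Identify $\sigma$ with the sum of the weight spaces of $L(\lambda)$ whose first coordinate is $\lambda_1$ \cite[II.2.11]{Jan}. The inclusion $\iota:\sigma\to F$ is $\cP'$-equivariant and the projection $\pi:F\to\sigma$ is $\cP$-equivariant. Consider the $G(\Q)$- and $\T$-equivariant maps
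\[
\cA_G(K^p\cP,\sigma)\xrightarrow{\phi_1}\cA_G(K^p\cP',\sigma)\xrightarrow{\phi_2}\cA_G(K,F)\xrightarrow{\phi_3}\cA_G(K^p\cP,\sigma)
\]
given by
\[
(\phi_1f)(g)=f(gt),\qquad(\phi_2f)(g)=\sum_{k\in G(\Z_p)/\cP'}k\,\iota f(gk),\qquad\phi_3f=\pi\circ f.
\]
The map $\phi_1$ is an isomorphism. Under Shapiro's lemma, $\phi_2$ is induced by a surjection $\Ind_{P'(\fp)}^{G(\fp)}\sigma\to F$, and $\phi_3$ by an injection $F\to\Ind_{P(\fp)}^{G(\fp)}\sigma$. By lemma~\ref{lm:ind}, the kernel of the first and the cokernel of the second have only constituents $F'\not\cong F$. So $\phi_2$ and $\phi_3$ induce isomorphisms on $H^*_+(-)_\mm$.

It remains to check that $\phi_3\phi_2\phi_1=U$. The cosets in $G(\Z_p)/\cP'$ correspond to lines in $\fp^n$. Lines outside $\langle e_2,\dots,e_n\rangle$ are represented by the $u\in U_P(\Z_p)/U_P(p\Z_p)$, and for these $\pi u\iota=1$. The other lines are represented by elements $ks$ with $k\in\cP$ and $s=(1\;2)$. Every weight of $\sigma$ has second coordinate at most $\lambda_2<\lambda_1$. So $\pi s\iota=0$, and hence $\pi ks\iota=0$.
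\end{proof}

\section{Ordinary eigenclasses}\label{sec:ord}

In this section we prove the following theorem.

\begin{thm}\label{thm:ord}
Let $n\ge3$ and $p>2n$. Let $\rho:G_\Q\to\GL_n(\fpb)$ be irreducible and unramified outside $Np$, with maximal ideal $\mm\subset\T$. Assume that there is a $g\in G_\Q$ such that $\omega(g)$ is not the quotient of two eigenvalues of $\rho(g)$, equal or not. Suppose that
\[
H^*_+(U_1(N)^p\cP,\sigma)^\ord_\mm\ne0
\]
for an irreducible representation $\sigma$ of $M(\fp)$. Then $\rho|_{G_p}$ has a one-dimensional Jordan--H\"older constituent.
\end{thm}

The hypothesis on $g$ and the conclusion are unchanged if $\rho$ is dualised or twisted by a character.

\subsection{Results used}\label{sub:used}

Let $\wt G=\Sp_{2n}$ and $d=n(n+1)/2$, and let $\wt\T$ be the spherical Hecke algebra of $\wt G$ outside $\Sigma$. Its Satake parameters lie in $\SO_{2n+1}$. Fix an isomorphism $\C\cong\qpb$. We use the following results.

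\smallskip
(A) Every mod~$p$ system of Hecke eigenvalues in the cohomology of $\GL_r/\Q$ or $\Sp_{2r}/\Q$, with or without compact support, has an attached semisimple Galois representation, of dimension $r$ or $2r+1$ respectively \cite[ch.~V]{Sch}. For $\GL_n$ and a maximal ideal with absolutely irreducible Galois representation, the map $H^*_c\to H^*$ is an isomorphism after localisation \cite[thm.~4.2]{NT}.

\smallskip
(B) Let $p>2n$. Consider a Siegel variety for $\GSp_{2n}$ of neat level, hyperspecial at an odd prime $\ell\ne p$. Localise its cohomology with coefficients in $\fpb$ at a maximal ideal of the Hecke algebra at $\ell$. If no root of the dual group takes the value $\ell$ on the Satake parameter, then the localisation vanishes in degrees less than $d$ \cite[thm.~1.5]{YZ}.

\smallskip
(C) Let $\pi$ be a discrete automorphic representation of $\wt G$ whose infinitesimal character is given by integers $k_1>\dots>k_n>0$. It has an Arthur parameter $\boxplus_i\Pi_i[d_i]$ \cite[thm.~1.5.2]{Art}, and a Galois representation $r_\pi:G_\Q\to\GL_{2n+1}(\qpb)$ matching its Satake parameters \cite[\S V.1]{Sch}. If some $d_i>1$, then every Satake parameter at an unramified prime $\ell$ has two eigenvalues with quotient $\ell$. If all $d_i=1$, then $r_\pi|_{G_p}$ is de Rham with Hodge--Tate weights $0,\pm k_1,\dots,\pm k_n$, and its Frobenius-semisimplified Weil--Deligne representation is $\bigoplus_i\rec(\Pi_{i,p})$. This representation is tempered and is the $L$-parameter of $\pi_p$. See \cite[thm.~2.1.1]{BLGGT}, \cite{Car1}, \cite{Car2}.

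\smallskip
(D) Arthur's local correspondence is compatible with parabolic induction after semisimplification \cite{Mou}. In particular, suppose that $\vartheta\boxtimes\pi'$ is a subquotient of the normalised Jacquet module of $\pi_p$ for the Levi subgroup $\GL_1\times\Sp_{2n-2}$. Then $\vartheta$ and $\vartheta^{-1}$ occur in the Weil group representation underlying the Weil--Deligne parameter of $\pi_p$.

\subsection{Choice of level and twist}\label{sub:twist}

Let $\wt P=G\ltimes\mathcal N$ be the Siegel parabolic. Here $x\in G$ is embedded as $\diag({}^tx^{-1},x)$, and $\mathcal N$ is the group of matrices $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ with $z$ symmetric. Let $\cS:\wt\T\to\T$ be the unnormalised Satake map. There is an integer $s$, depending only on $n$, with the following property. If $\mm'$ is attached to $\rho'$, then $\cS^{-1}(\mm')$ is attached to
\[
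\wt\rho'=\rho'\omega^s\oplus1\oplus(\rho'\omega^s)^\vee .
\]

Choose a prime $q\nmid Np$ with $q\not\equiv1\pmod p$ and $q>4n(n+2)+1$. Let $\Sigma$ be the set of primes dividing $Npq$. Let $\cJ$ be the kernel of $\cP\to\GL_{n-1}(\fp)$, and let $\chi$ be the character $x\mapsto x_{11}\equiv\det x\pmod p$ of $\cJ$. From now on $K=K^p\cJ$, where $K^p$ is the principal congruence subgroup of level $Nq$. It is neat. We view $\chi^r$ as a $t$-module with $h=1$.

The group $K$ is normal in $U_1(N)^p\cP$, and the action of the finite quotient on $\cA_G(K,\sigma)$ commutes with $\T$ and $U$. Also $\sigma|_\cJ$ is a sum of copies of some $\chi^r$. By the Hochschild--Serre spectral sequence, $H^*_+(K,\chi^r)^\ord_\mm\ne0$.

Let $\cM$ be the set of maximal ideals attached to the twists of $\rho$ and $\rho^\vee$ by characters modulo $pq$. Let $e$ be the largest integer such that $H^e_+(K,\chi^r)^\ord_{\mm'}\ne0$ for some $r$ and some $\mm'\in\cM$. The virtual cohomological dimension of $\mathrm{SL}_n(\Z)$ gives
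\begin{equation}\label{eq:vcd}
e\le n(n-1)/2=d-n .
\end{equation}

\begin{lm}\label{lm:twist}
After replacing $\mm$ by another element of $\cM$, and $\rho$ accordingly, we may assume the following.
\begin{enumerate}
\item $H^e_G(K,\chi^{n+1})^\ord_\mm\ne0$.
\item For some prime $\ell\notin\Sigma$, $\ell\neq 2$, no quotient of two eigenvalues of $\wt\rho(\Frob_\ell)$ equals $\ell$.
\end{enumerate}
\end{lm}

\begin{proof}
Start with a pair $(r,\mm')$ that realises $e$. Let $\psi=\psi_p\psi_q$ be a character modulo $pq$, viewed as a character of $(\A^\infty)^\times/\Q^\times_{>0}$. Multiplication by $\psi\circ\det$ on $\cA_G$ commutes with $G(\Q)^+$. It shifts $r$ according to $\psi_p$, twists the Galois representation by $\psi^{\pm1}$, multiplies $U$ by a root of unity, and multiplies the action of the non-trivial element of $G(\Q)/G(\Q)^+$ by $\psi(-1)$. So (1) holds for a suitable $\psi_p$ and every $\psi_q$ of a suitable parity.

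The original $\rho$ and $\omega$ are unramified at $q$. So we may assume that $g$ maps to a generator of $\Gal(\Q(\zeta_q)/\Q)$. As $\psi_q$ varies with fixed parity, the eigenvalues of the new $\wt\rho(g)$ are $1$ and $(yy_i)^{\pm1}$, where the $y_i$ are fixed and $y$ takes $(q-1)/2$ values. By hypothesis $y_i/y_j\ne\omega(g)^{\pm1}$ for all $i,j$. The equations $yy_i=\omega(g)^{\pm1}$ and $y^2y_iy_j=\omega(g)^{\pm1}$ exclude at most $2n(n+2)$ values of $y$. Choose another value and apply the Chebotarev density theorem.
\end{proof}

Put $\wt\mm=\cS^{-1}(\mm)$. The constituents of $\wt\rho$ have dimensions $n,n,1$. So by (A), every $\mm'$ in the support of the cohomology of $G$ with $\cS^{-1}(\mm')=\wt\mm$ lies in $\cM$. We write a superscript $\dagger$ for the ordinary part of the localisation at $\wt\mm$.

\subsection{The Siegel stratum}

In $\wt G$ we have $t=\diag(p,1,\dots,1,p^{-1},1,\dots,1)$. Let $Q$ be the stabiliser of the line $\langle e_1\rangle$. Its Levi subgroup is $\GL_1\times\Sp_{2n-2}$. Its unipotent radical $U_Q$ is generated by $U_P$ and the subgroup of $\mathcal N$ where $z_{ij}=0$ for $i,j>1$.

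Put $\mathcal N_0=\mathcal N(\Z_p)$. Let $\wt\cJ\subset\wt G(\Z_p)$ be the preimage of the reduction of $\cJ\ltimes\mathcal N_0$ modulo $p$. Let $\wt K=\wt K^p\wt\cJ$, with $\wt K^p$ principal of level $Nq$, and put $K_{\wt P}=\wt K\cap\wt P(\A^\infty)$. The group $\wt\cJ$ has an Iwahori decomposition with respect to $Q$. For both $\wt K$ and $K_{\wt P}$, the sum defining $U$ runs over $U_Q(\Z_p)/tU_Q(\Z_p)t^{-1}$. Hence restriction of functions from $\wt G$ to $\wt P$ commutes with $U$.

Let $V=\Sym^{p-1}\cO^{2n}$, with $h=p^{p-1}t$. Modulo $\varpi$, the map $h$ is the projection onto the monomial $v=e_{n+1}^{p-1}$ along the other monomials. Taking the coefficient of $v$ defines a surjection of $t$-modules $\varphi:V\to\F$, where $\F$ has trivial action and $h=1$.

\begin{prop}\label{prop:shift}
We have $H^d_{\wt P}(K_{\wt P},V)^\dagger\ne0$.
\end{prop}

\begin{proof}
Let $D$ be $V$ or $\F$. Strong approximation for $\mathcal N$ and Shapiro's lemma identify the Hochschild--Serre spectral sequence for $\mathcal N(\Q)\subset\wt P(\Q)$ with
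\[
E_2^{i,j}(D)=H^i_G(K,H^j(\mathcal N_0,D))\Rightarrow H^{i+j}_{\wt P}(K_{\wt P},D).
\]
It is equivariant for $\wt\T$ and $U$. On $E_2$ the algebra $\wt\T$ acts through $\cS$. The operator $U$ is that of the $t$-module $H^j(\mathcal N_0,D)$, on which $h$ is the map to $H^j(t\mathcal N_0t^{-1},D)$ induced by $t$ and $h$, followed by corestriction.

The ring $H^*(\mathcal N_0,\F)$ is the exterior algebra on the coordinates $z_{ij}$, $i\le j$. Conjugation by $t$ multiplies $z_{11}$ by $p^2$ and $z_{1j}$ by $p$ for $j>1$, and it fixes the other coordinates. So $h$ fixes the monomials divisible by $Z=z_{11}\wedge\dots\wedge z_{1n}$ and kills the other monomials. The $d-n$ classes $z_{ij}$ with $i,j>1$ are fixed by $\cJ$. In top degree, $H^d(\mathcal N_0,\F)=\chi^{n+1}$ with $h=1$.

\medskip
\emph{Claim:} If $D'$ is a subquotient of the $t$-module $H^j(\mathcal N_0,D)$, then $H^i_G(K,D')^\dagger=0$ for $i>e$.
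\medskip

Call a finite $t$-module \emph{elementary} if it has a filtration whose graded pieces are powers of $\chi$ with $h\in\{0,1\}$. This property passes to subquotients and extensions. The vanishing holds for elementary modules, by the choice of $e$ and because $U=0$ when $h=0$.

The group $\cJ\ltimes\mathcal N_0$ is an extension of $\fp^\times$ by a pro-$p$ group. In $V/\varpi$ and in $H^j(\mathcal N_0,\F)$, the kernel of $h$ is stable under the group, and $h=1$ on the quotient. So $V/\varpi^r$ and $H^j(\mathcal N_0,\F)$ are elementary. By d\'evissage, so are $H^j(\mathcal N_0,V/\varpi^r)$ and its submodule $H^j(\mathcal N_0,V)/\varpi^r$. Hence every finite subquotient of $H^j(\mathcal N_0,D)$ is elementary. This treats the torsion submodule of $D'$, and Nakayama's lemma treats the torsion-free quotient. The claim follows.

\medskip
By \eqref{eq:vcd} we can choose $e$ distinct coordinates $z_{ij}$ with $i,j>1$. Let $Z'$ be their product, and $Z''$ the product of the remaining coordinates with $i,j>1$. Consider the map of $t$-modules
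\[
\Phi:H^{d-e}(\mathcal N_0,V)\to H^d(\mathcal N_0,\F),\qquad x\mapsto\varphi(x)\cup Z'.
\]
The vector $v$ is fixed by all $z\in\mathcal N_0$ with zero first row. So $v\otimes(Z\wedge Z'')$ is a cocycle in the Koszul complex computing $H^*(\mathcal N_0,V)$, and its class maps to a generator under $\Phi$. Thus $\Phi$ is surjective. By the claim applied to $\ker\Phi$, the induced map
\[
E_2^{e,d-e}(V)^\dagger\to E_2^{e,d}(\F)^\dagger
\]
is surjective. The target is non-zero by lemma~\ref{lm:twist}(1). Choose $\bar x$ in the source with non-zero image.

By the claim, all differentials vanish on $\bar x$. So $\bar x$ is represented by a class $x\in H^d_{\wt P}(K_{\wt P},V)^\dagger$ in the $e$-th step of the filtration. We must show that $x\ne0$.

Each $z_{ij}$ with $i,j>1$ extends to a homomorphism $\cJ\ltimes\mathcal N_0\to\F$, and so defines a class in $H^1_{\wt P}(K_{\wt P},\F)$. Taking products gives a class $\wt Z'\in H^e_{\wt P}(K_{\wt P},\F)$ that maps to $\pm Z'$ in $E_2^{0,e}(\F)$. By multiplicativity of the spectral sequence, $\varphi(x)\cup\wt Z'$ has image $\pm\Phi(\bar x)$ in $E_\infty^{e,d}(\F)$. No non-zero differential ends in the top row $j=d$, so $E_\infty^{e,d}(\F)\subseteq E_2^{e,d}(\F)$. Hence $\varphi(x)\cup\wt Z'\ne0$, and $x\ne0$.
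\end{proof}

\subsection{Lifting to characteristic zero}

Let $\wt X$ be the locally symmetric space of $\wt G$ of level $\wt K$. It has real dimension $2d$. Let $\partial\wt X$ be its Borel--Serre boundary.

\begin{lm}\label{lm:lift}
The module $H^d(\wt X,V)^\dagger$ is non-zero and $\cO$-torsion-free.
\end{lm}

\begin{proof}
The space for $\wt G$ of principal level $Npq$ is a connected component of a Siegel variety. The Hecke algebra of $\wt G(\Q_\ell)$ is a subalgebra of that of $\GSp_{2n}(\Q_\ell)$, and it preserves the components. The values of the roots on a Satake parameter are quotients of eigenvalues of its image in $\SO_{2n+1}$. So by lemma~\ref{lm:twist}(2) and (B), the mod~$p$ cohomology of this space, localised at $\wt\mm$, vanishes below degree $d$.

By Hochschild--Serre the same holds for $\wt X$ with coefficients in $V/\varpi$ or its dual. Spherical double cosets of $\wt G$ are stable under inversion. So Poincar\'e duality gives $H^i_c(\wt X,V/\varpi)_{\wt\mm}=0$ for $i>d$. It follows that $H^d(\wt X,V)_{\wt\mm}$ is torsion-free and that $H^{d+1}_c(\wt X,V)_{\wt\mm}=0$. In particular $H^d(\wt X,V)_{\wt\mm}\to H^d(\partial\wt X,V)_{\wt\mm}$ is surjective.

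The locally symmetric space $X_{\wt P}$ of $\wt P$ of level $K_{\wt P}$ is open in $\partial\wt X$. It is a bundle of compact tori over the space for $G$ of level $K$. By (A) and the Leray spectral sequence, the map $H^d_c(X_{\wt P},V)\to H^d(X_{\wt P},V)$ is an isomorphism after localisation at $\wt\mm$. This map factors through $H^d(\partial\wt X,V)$. Therefore the restriction map
\[
H^d(\wt X,V)_{\wt\mm}\to H^d(X_{\wt P},V)_{\wt\mm}=H^d_{\wt P}(K_{\wt P},V)_{\wt\mm}
\]
is surjective. It commutes with $U$, and we conclude by prop.~\ref{prop:shift}.
\end{proof}

Put $\kappa=p-1+n$. The infinitesimal character of $V$ is $(\kappa,n-1,\dots,1)$. The idea of choosing the weight so that the next lemma holds comes from \cite[\S4.3]{ACC}.

\begin{lm}\label{lm:bdry}
We have $H^*(\partial\wt X,V)_{\wt\mm}[1/p]=0$.
\end{lm}

\begin{proof}
Suppose that a stratum with Levi subgroup $\GL_{n_1}\times\dots\times\GL_{n_k}\times\Sp_{2r}$ contributes. By (A), $\wt\rho$ is then a sum of representations of dimensions $n_1,n_1,\dots,n_k,n_k,2r+1$. So only the Siegel stratum can contribute.

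By Kostant's theorem, the rational cohomology of that stratum is built from the cohomology of $G$ with coefficients in algebraic representations of infinitesimal character $(\pm\kappa,\pm(n-1),\dots,\pm1)$. By (A), after localisation this cohomology is interior. So it comes from automorphic representations that are unitary up to twist \cite{BG}. It therefore vanishes unless the coefficients are self-dual up to twist \cite[II.6.12]{BW}. That would require the set $\{\pm\kappa,\pm(n-1),\dots,\pm1\}$, for the given signs, to be symmetric about its mean. But the gap at one end of this set is at least $p$, and since $n\ge3$ the gap at the other end is at most $2n-2<p$.
\end{proof}

\begin{proof}[Proof of thm.~\ref{thm:ord}]
By lemmas~\ref{lm:lift} and~\ref{lm:bdry}, the space $H^d(\wt X,V)^\dagger[1/p]$ is non-zero and lies in the interior cohomology. By \cite{BG} there is a discrete automorphic representation $\pi$ of $\wt G$ with the following properties. Its infinitesimal character is $(\kappa,n-1,\dots,1)$. The semisimplified reduction of $r_\pi$ is $\wt\rho$. The operator $p^{p-1}[\wt\cJ t\wt\cJ]$ has an eigenvalue on $\pi_p^{\wt\cJ}$ that is a $p$-adic unit. By lemma~\ref{lm:twist}(2), all $d_i$ in (C) equal $1$.

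The modulus character of $Q$ takes the value $p^{-2n}$ at $t$. So the non-zero eigenvalues of $[\wt\cJ t\wt\cJ]$ have the form $p^n\vartheta(p)$, where $\vartheta\boxtimes\pi'$ is a subquotient of the normalised Jacquet module of $\pi_p$ along $Q$ \cite[\S4.1]{Cas}. Here $\vartheta$ is unramified, since $\wt\cJ$ contains $\GL_1(\Z_p)$. We thus obtain such a $\vartheta$ with $\vartheta(p)$ of valuation $-\kappa$. By (C) and (D), both $\vartheta$ and $\vartheta^{-1}$ occur in the Weil--Deligne representation of $r_\pi|_{G_p}$.

Let $\mathbf D$ be the weakly admissible filtered module of $r_\pi|_{G_p}$. It has a Frobenius slope $-\kappa$. Its smallest Hodge slope is also $-\kappa$, and this has multiplicity one. As the Newton polygon lies above the Hodge polygon, $-\kappa$ is the smallest Frobenius slope, and the corresponding part $\mathbf D_0$ has rank one. It is stable under Frobenius and the descent data, inertia acts trivially on it, and monodromy kills it. Moreover
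\[
-\kappa\le t_H(\mathbf D_0)\le t_N(\mathbf D_0)=-\kappa,
\]
so $\mathbf D_0$ is weakly admissible. Hence $r_\pi|_{G_p}$ has a constituent that is a crystalline character of Hodge--Tate weight $\pm\kappa$.

On $I_p$ this character reduces to $\omega^{\pm n}$, which is non-trivial since $0<n<p-1$. So its reduction is not the middle summand of $\wt\rho=\rho\omega^s\oplus1\oplus(\rho\omega^s)^\vee$. It is therefore a constituent of $\rho\omega^s|_{G_p}$ or of its dual.
\end{proof}

\section{Counterexamples to the conjecture}\label{sec:proof}

\begin{proof}[Proof of thm.~\ref{thm:precise}]
We know from prop.~\ref{prop:local} that $F_1\in W^?(\tau)$. Let $\rho|_{I_p}\cong\tau$. Frobenius permutes the $n$ distinct characters in $\tau$ transitively, so $\rho|_{G_p}$ is irreducible.

Choose $g\in I_p$ such that $\omega_n(g)$ generates $\F_{p^n}^\times$. If $\omega(g)$ were a quotient of eigenvalues of $\rho(g)$, we would have
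\[
mp^i\equiv mp^j+(1+p+\dots+p^{n-1})\pmod{p^n-1}
\]
for some $i,j$. All digits of $m$ are at most $p-3$, so no carrying occurs, and the two sides have different digit sums. This is impossible. So thm.~\ref{thm:ord} applies to $\rho$.

Suppose that $F_1\in W(\rho)$, say in level $N$. By thm.~\ref{thm:ord} we have $H^*_+(U_1(N)^p\cP,\sigma)^\ord_\mm=0$, with $\sigma$ as in prop.~\ref{prop:local}. The first two entries of $\alpha-\eta$ differ by $p-1-(a-b)>0$, and $F_1$ occurs once in $I$. So prop.~\ref{prop:cycling} gives a constituent $F'\not\cong F_1$ of $I$ with $H^*(\Gamma_1(N),F')_\mm\ne0$. By prop.~\ref{prop:local}, $F'$ is regular and $F'\notin W^?(\tau)$. Thus $F'\in W(\rho)\setminus W^?(\tau)$.
\end{proof}

\begin{proof}[Proof of thm.~\ref{thm:main}]
Since $p>2n\ge n+4$, we may take $(a,b,c)=(n+1,n-1,n-4,\dots,0)$ in \eqref{eq:abc}. It suffices to construct an odd $\rho$ with $\rho|_{I_p}\cong\tau$.

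By weak approximation for monic polynomials, there is a number field $L$ of degree $n$ in which $p$ is inert and which has at most one real place. The character $\omega_n^m$ extends to a character of finite order of the absolute Galois group of $L\otimes\Q_p$. By \cite[lemma~4.1.1]{CHT}, it is the restriction to inertia of a character $\psi:G_L\to\fpb^\times$. Put $\rho=\Ind_{G_L}^{G_\Q}\psi$. Then $\rho|_{I_p}\cong\tau$, so $\rho$ is irreducible and tame at $p$. Complex conjugation permutes the $n$ lines of the induced representation and fixes at most one of them. So the multiplicities of its eigenvalues $1$ and $-1$ differ by at most one, which means that $\rho$ is odd \cite[def.~6.6]{Her}. By thm.~\ref{thm:precise}, $W(\rho)\ne W^?(\tau)$.

Now let $n$ be even. By the Grunwald--Wang theorem we may take $L$ cyclic over $\Q$ and totally imaginary, hence CM. Choose an algebraic Hecke character of $L$ whose exponents at infinity are $0,1,\dots,n-1$, with conjugate exponents summing to $n-1$. After multiplying it by a character of finite order, possibly ramified at $p$, we may assume that its mod~$p$ Galois character is $\psi$.

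We normalise its automorphic induction \cite[\S III.6]{AC} as in \cite[\S10]{Her}. The result is a cuspidal, regular algebraic representation of $\GL_n(\A)$ of weight zero, whose Galois representation reduces to $\rho$. By \cite[\S3.5]{Clo} it contributes to $H^*_+(U_1(N)^pK_p,\C)$ for some $N$ prime to $p$ and some open $K_p\subset G(\Z_p)$. So
\[
H^*_+\big(U_1(N),\Ind_{K_p}^{G(\Z_p)}\F\big)_\mm=H^*_+(U_1(N)^pK_p,\F)_\mm\ne0 .
\]
By d\'evissage, $H^*(\Gamma_1(N),F)_\mm\ne0$ for some Serre weight $F$.
\end{proof}

\begin{rk}
There are $\binom{p-5}{n-1}$ choices of $(a,b,c)$ in \eqref{eq:abc}, and they give distinct $\tau$. For fixed $n$, the conjecture therefore fails for a proportion $\gg1/p$ of the tame inertial representations that extend to $G_p$. This is the same order of magnitude as the proportion that fail to be generic of any fixed depth.

Some of these $\tau$ are mildly generic. The weight $(a-p,b+1,b,c_1+1,c_2,\dots,c_{n-3})$ is a $\tau$-weight. If $a-b\ge n+2$, its dominant permutation is $1$-deep in the lowest alcove. So $\tau$ is then $1$-generic in the sense of \cite[def.~6.27]{Her}.
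\end{rk}

\begin{thebibliography}{AGIKMS}

\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem[Art]{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[AC]{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem[ADP]{ADP} A. Ash, D. Doud, D. Pollack, \emph{Galois representations with conjectural connections to arithmetic cohomology}, Duke Math. J. 112 (2002).

\bibitem[AS]{AS} A. Ash, W. Sinnott, \emph{An analogue of Serre's conjecture for Galois representations and Hecke eigenclasses in the mod $p$ cohomology of $\GL(n,\Z)$}, Duke Math. J. 105 (2000).

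\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BLL]{BLL} R. Bartlett, B. Le Hung, B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.

\bibitem[BGK]{BGK} B. Bhatt, T. Gee, M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[BG]{BG} A. Borel, H. Garland, \emph{Laplacian and the discrete spectrum of an arithmetic group}, Amer. J. Math. 105 (1983).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

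\bibitem[Car1]{Car1} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[Car2]{Car2} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CN]{CN} A. Caraiani, J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[Cas]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[Cha]{Cha} L. Chastkofsky, \emph{Projective characters for finite Chevalley groups}, J. Algebra 69 (1981).

\bibitem[Clo]{Clo} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

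\bibitem[DL]{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[EGH]{EGH} M. Emerton, T. Gee, F. Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).

\bibitem[GHS]{GHS} T. Gee, F. Herzig, D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Her]{Her} F. Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. 149 (2009).

\bibitem[Hev]{Hev} B. Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.

\bibitem[Jan81]{Jan81} J. C. Jantzen, \emph{Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig}, J. Algebra 70 (1981).

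\bibitem[Jan03]{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., AMS, 2003.

\bibitem[KW]{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. 178 (2009).

\bibitem[LL]{LL} D. Le, B. Le Hung, \emph{The weight part of Serre's conjecture over CM fields}, arXiv:2501.02382.

\bibitem[LLL]{LLL} D. Le, B. Le Hung, B. Levin, \emph{Weight elimination in Serre-type conjectures}, Duke Math. J. 168 (2019).

\bibitem[LLLM]{LLLM} D. Le, B. Le Hung, B. Levin, S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[Mou]{Mou} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21 (2017).

\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).

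\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[YZ]{YZ} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\end{thebibliography}

\end{document}
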